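\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Integrality of the WRT invariants via open books]{On the integrality of the
Witten--Reshetikhin--Turaev\\[2mm] invariants via open books}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Mathematics Classification (2020):} Primary 57K31; Secondary 57K16, 18M20.}

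\begin{abstract}
We give a short proof of the theorem of Beliakova, Chen and Le that the $SU(2)$ and
$SO(3)$ quantum invariants of 3--manifolds containing colored links are algebraic
integers at all roots of unity. The proof works for every modular category whose
invariants of links in $S^3$ are integral.
\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

The Witten--Reshetikhin--Turaev (WRT) invariant \cite{Wi,RT} of a 3-manifold is computed
from a surgery presentation. One takes a sum of colored Jones polynomials at a root of
unity, which is an algebraic integer, and divides it by one Gauss sum for each surgery
component. The integrality problem asks whether these denominators always cancel.

At roots of unity of odd prime order the cancellation was discovered by Murakami \cite{Mu},
and proved for all 3-manifolds with links by Masbaum and Roberts \cite{MR}. Other Lie
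groups were treated, still at prime orders, in \cite{MW,TY,Le2}. Habiro \cite{Ha} reached
all roots of unity for integral homology spheres, and Habiro and Le \cite{HL} extended his
result to all simple Lie algebras. For $SO(3)$ the restriction on homology was weakened by
Le \cite{Le3} and removed by Beliakova and Le \cite{BL}. Finally, Beliakova, Chen and Le
\cite{BCL} proved the following two theorems.

\begin{Thm}\label{main1}
Let $L'$ be a colored link in a closed oriented 3-manifold $M$. Then
$\tau^{SU(2)}_{M,L'}(\xi)$ is an algebraic integer for every root of unity $\xi$.
\end{Thm}

\begin{Thm}\label{main2}
For the same pairs $(M,L')$, the number $\tau^{SO(3)}_{M,L'}(\xi)$ is an algebraic integer
for every root of unity $\xi$ of odd order.
\end{Thm}

Their proof, the only one in this generality that we know of, cancels the denominators one
surgery component at a time. It needs an extension of Habiro's cyclotomic expansion, a
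divisibility theorem resting on Andrews' $q$-series identity, an analysis of Gauss sums at
the prime $2$, and the classification of linking pairings.

In this paper we prove both theorems without any of these tools. We keep the normalization
of \cite{BCL}, and allow all colors and all the fourth roots of $\xi$ admitted there. The
argument involves no computation specific to $sl_2$, so we carry it out in the following
form.

\begin{Thm}\label{main3}
Let $\cC$ be a modular category. Suppose that the $\cC$-invariants of all colored links in
$S^3$ lie in the ring of integers $\cO$ of some number field. Then the $\cC$-invariant of
every colored link in every closed oriented 3-manifold, normalized to be $1$ on the empty
$S^3$, is an algebraic integer.
\end{Thm}

There are two ideas. First, an open book with \emph{connected} binding expresses the
invariant as a sum of quantum dimensions times traces, with no denominator in front.
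Second, these traces are integral because Dehn twists have finite order and
\emph{normalize} the ring of operators defined by links in the thickened page. That ring is
a finitely generated abelian group, by the integrality of link invariants in $S^3$ alone.

Theorem \ref{main3} also applies to the modular categories attached to simple Lie algebras
of higher rank (Remark \ref{higher}). The method of \cite{BCL} does not reach them, and we
know of no earlier proof for arbitrary manifolds and orders. On the other hand, we do not
recover the cyclotomic expansion or the divisibility theorems of \cite{BCL}, which have
their own interest.

The closest earlier argument is due to Gilmer \cite{Gi}. He \emph{assumes} that the
invariants of all 3-manifolds have a common denominator, and deduces the existence of
invariant lattices and the integrality of traces. We go in the opposite direction, and need
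a common denominator only for links in one fixed manifold, where it is evident. The
description of Dehn twists by curves carrying the surgery color is standard; see Roberts
\cite{Ro}. So is the computation of invariants of open books by traces. Lemma \ref{form}
is Burnside's classical trace argument (compare \cite{Ba}), and Proposition \ref{key} is a
variant of the familiar fact that the normalizer of an order is bounded modulo scalars.
The reduction of Theorems \ref{main1} and \ref{main2} to the modular case uses the symmetry
principle of Kirby and Melvin \cite{KM}, in the same way as \cite{BCL}.

We use no result of \cite{BCL}. We quote the standard facts on link invariants, modular
categories and their TQFTs listed in Section \ref{notations}, and the classical topological
facts (T1), (T2) of Section \ref{books}. None of them says anything about the integrality of
3-manifold invariants.

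Section \ref{notations} contains the definitions and the strategy. Section \ref{algebra} is
linear algebra, and Section \ref{books} gives the open book formula. They are combined in
Section \ref{modular} to prove Theorem \ref{main3}. Theorems \ref{main2} and \ref{main1}
are deduced in Sections \ref{so3} and \ref{su2}.

\section{The colored Jones polynomial and the WRT invariant}\label{notations}

\subsection{Notations}
Let $\xi$ be a root of unity of order $r\ge2$, and fix a fourth root $\zeta=\xi^{1/4}$.
Either $\zeta$ has order $4r$, or $r$ is odd and $\zeta$ has order $r$ or $2r$. Put
$[n]=(\zeta^{2n}-\zeta^{-2n})/(\zeta^2-\zeta^{-2})$.

The 3-manifolds whose invariants we consider are closed, connected and oriented. Links are
framed and oriented. The signature of the linking matrix of $L\subset S^3$ is denoted by
$\sigma(L)$.

\subsection{The colored Jones polynomial}
For a link $L\subset S^3$ with linking matrix $(\ell_{ij})$, let $J_L(\bn)$ be the value at
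$q^{1/4}=\zeta$ of the colored Jones polynomial. The color $n_i$ is the dimension of the
$sl_2$-module on the $i$-th component, and the $0$-framed unknot of color $n$ has value
$[n]$. We use three known properties \cite{KM,Le1}.

\begin{enumerate}
\item[(J1)] The colored Jones polynomial lies in $\Z[q^{\pm1/4}]$. It lies in
$\Z[q^{\pm1}]$ if all colors are odd.
\item[(J2)] As a function of one color $n_i$, the number $J_L(\bn)$ has period $2r$,
changes sign under $n_i\mapsto 2r-n_i$, and vanishes if $r$ divides $n_i$.
\item[(J3)] (Symmetry principle.) For $0<n_i<r$, replacing $n_i$ by $r-n_i$ multiplies
$J_L(\bn)$ by $-\zeta^{re}$, where
$$e=2+(r-2)\,\ell_{ii}+2\sum_j\ell_{ij}(n_j-1).$$
\end{enumerate}

\subsection{The WRT invariant}\label{wrt}
Let $I^{SU(2)}=\{1,2,\dots,r-1\}$ and, for odd $r$, let $I^{SO(3)}=\{1,3,\dots,r-2\}$.
Suppose $(M,L')$ is obtained from $(S^3,L')$ by surgery along an $m$-component link $L$,
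and $L'$ has colors $\bs$. Set
\begin{equation}\label{F}
F^G_{L\sqcup L'}=\sum_{\bn\in(I^G)^m}[n_1]\cdots[n_m]\;J_{L\sqcup L'}(\bn,\bs).
\end{equation}
In \cite{BCL} each $n_i$ runs from $0$ to $4r-1$ (over odd values for $SO(3)$) and the sum
is divided by $4^m$. By (J2) this gives the same number.

Let $F^G_\pm$ be the sum \eqref{F} for the unknot with framing $\pm1$ and empty $L'$. These
two numbers are complex conjugate. Put $\cD^G=|F^G_+|$ and
\begin{equation}\label{tauG}
\tau^G_{M,L'}(\xi)=\frac{F^G_{L\sqcup L'}}
{(F^G_+)^{\beta_+}\,(F^G_-)^{\beta_-}\,(\cD^G)^{\beta}}\ ,
\end{equation}
where the linking matrix of $L$ has $\beta_+$ positive, $\beta_-$ negative and $\beta$ zero
eigenvalues. When $G=SU(2)$ and $\zeta$ has order $2r$, the numbers $F^G_\pm$ vanish and
there is no invariant. This case is excluded, as it is in \cite{BCL}.

When $G=SO(3)$ and $L'$ has even colors, \eqref{tauG} is multiplied in \cite{BCL} by a power
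of $\zeta$ to make it an invariant. A root of unity has no effect on integrality, and we
omit it.

\subsection{Modular categories}\label{mtc}
A modular category $\cC$ is a ribbon fusion category over $\C$ whose matrix $(S_{jk})$ of
Hopf link invariants is invertible. The facts in this subsection can be found in
\cite[Chapter II]{Tu} and \cite[Sections 3.1, 4.1]{BK}.

Let $V_i$, $i\in I$, be the simple objects, with quantum dimensions $d_i\neq0$ and twists
$\theta_i$. They form a basis of the complex fusion algebra $R$. A \emph{colored link} is a
link whose components are labeled by simple objects. Its invariant $J$ in $S^3$ extends
multilinearly to labels in $R$, and we write $L(a)$ for $L$ with all components labeled by
$a\in R$. The invariant $J$ obeys the following rules.

\begin{enumerate}
\item[(M1)] Two parallel copies of a component labeled $a$ and $b$ may be replaced by one
copy labeled $ab$. A component labeled $1$ may be erased. Adding $1$ to the framing of a
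component colored $V_i$ multiplies the invariant by $\theta_i$.
\end{enumerate}

Let $F_\pm=\sum_i\theta_i^{\pm1}d_i^2$. Then $F_+F_-=\sum_i d_i^2\neq0$. Fix a square root
$\cD$ of this number, and put
$$\kappa=F_+/\cD,\qquad \omega=\cD^{-1}\sum_i d_iV_i,\qquad
\omega_\pm=\cD^{-1}\sum_i\theta_i^{\pm1}d_iV_i .$$

\begin{enumerate}
\item[(M2)] The characters $\phi_k(V_j)=S_{jk}/d_k$, $k\in I$, define an algebra
isomorphism $R\cong\C^I$, and $\phi_k(\omega_\pm)=(\kappa/\theta_k)^{\pm1}$. The numbers
$\kappa$ and $\theta_k$ are roots of unity (Vafa's theorem). Consequently $\omega_+$ and
$\omega_-$ have finite multiplicative order in $R$.
\end{enumerate}

The invariant of a pair $(M,L')$, presented by surgery along $L$, is
\begin{equation}\label{tau}
\tau(M,L')=\kappa^{-\sigma(L)}\,J\big(L(\omega)\sqcup L'\big).
\end{equation}
Since $F_\pm=\kappa^{\pm1}\cD$, this is the same normalization as in \eqref{tauG}. The
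rules (M1) pass from $J$ to $\tau$.

\subsection{The trace formula}\label{tqft}
Let $\Sigma$ be a compact connected oriented surface with one boundary circle. Let $\hS$
be $\Sigma$ capped off with a disk with center $*$. In $\hS\times S^1$, where
$S^1=[0,1]/(0\sim1)$, consider the knot $K=\{*\}\times S^1$ with the product framing.

Let $\cL$ be the monoid of isotopy classes of colored links in $\Sigma\times(0,1)$. The
product $xy$ is $x$ stacked above $y$, and the unit is the empty link. Representations of
$\cL$ are extended linearly to the monoid algebra $\C[\cL]$.

\begin{thm}[{\cite[Chapters III, IV]{Tu}; see also \cite{BHMV}}]\label{trace}
For each $i\in I$ there is a finite-dimensional complex representation $\rho_i$ of $\cL$
such that
\begin{equation}\label{tr}
\tr\rho_i(x)=\cD^{-1}\,\tau\big(\hS\times S^1,\;x\sqcup K(V_i)\big)
\qquad\text{for all }x\in\cL.
\end{equation}
\end{thm}

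This is all we need from the Reshetikhin--Turaev TQFT. The operator $\rho_i(x)$ is the one
assigned to the cylinder $\hS\times[0,1]$ containing $x$ and a vertical strand through $*$
colored $V_i$. Multiplicativity is the gluing axiom, and \eqref{tr} is the usual formula for
the trace of a cobordism. No framing anomaly occurs, since only cylinders are glued, by the
identity map. The factor $\cD^{-1}$ converts $\tau$ to the TQFT normalization, in which
$S^2\times S^1$ has invariant $1$.

\subsection{Strategy for the proof of Theorems \ref{main1} and \ref{main2}}
We show in Proposition \ref{book} that, up to a root of unity,
$$\tau(M,L')=\sum_i d_i\,\tr\rho_i(x\,t_1\cdots t_p),$$
where $x\in\cL$ and each $t_j\in\C[\cL]$ represents a Dehn twist. Each $t_j$ has $\cD$ in
its denominator, and we make no attempt to cancel it. Instead we use conjugation by $t_j$,
which takes links to links and so has no denominator. Conjugation controls only the ratios
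of eigenvalues. The missing scalar is controlled by the determinant, which is a root of
unity.

\section{Basic integrality: linear algebra}\label{algebra}

\subsection{Operators normalizing a ring}
For a subring $A$ of $\End(W)$, we write $\C A$ for its complex linear span. Subrings contain
the identity.

\begin{prop}\label{key}
Let $W$ be a finite-dimensional complex vector space, and let $A\subset\End(W)$ be a subring
that is finitely generated as an abelian group. Suppose $t_1,\dots,t_p\in\C A$ have finite
multiplicative order and satisfy $t_jA\subset At_j$. Then for every $a\in A$, the
eigenvalues of $a\,t_1\cdots t_p$ are algebraic integers.
\end{prop}

\begin{proof}
All the operators involved lie in $\C A$, so they act on the composition factors of the
$\C A$-module $W$. The hypotheses hold on each factor, and every eigenvalue occurs on some
factor. We may therefore assume that $W$ is simple. By Burnside's theorem, $\C A=\End(W)$.

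Put $t=t_1\cdots t_p$. Then $tAt^{-1}\subset A$, and $\det t$ is a root of unity. The linear
map
$$\Phi\colon\End(W)\to\End(W),\qquad \Phi(y)=a\,t\,y\,t^{-1},$$
sends the finitely generated abelian group $A$ into itself. So $P(\Phi)$ vanishes on $A$
for some monic $P\in\Z[X]$. Since $A$ spans $\End(W)$, we have $P(\Phi)=0$. Thus the
eigenvalues of $\Phi$ are algebraic integers.

Let $\alpha$ be an eigenvalue of $at$, and let $\mu_1,\dots,\mu_d$ be the eigenvalues of $t$
with multiplicity, where $d=\dim W$. Under $\End(W)=W\otimes W^*$ we have
$\Phi=at\otimes(t^{-1})^*$, so each $\alpha/\mu_k$ is an eigenvalue of $\Phi$. Hence
$$\alpha^d=\det t\cdot\prod_{k=1}^d\frac{\alpha}{\mu_k}$$
is an algebraic integer, and so is $\alpha$.
\end{proof}

\subsection{The trace form}
The next lemma lets us check the hypotheses of Proposition \ref{key} by looking at traces.

\begin{lemma}\label{form}
Let $\rho$ be a finite-dimensional semisimple complex representation of a monoid $\cL$, and
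let $\chi=\tr\rho$.

a) If $u\in\C[\cL]$ and $\chi(uy)=0$ for all $y\in\cL$, then $\rho(u)=0$.

b) If $\chi(\cL)$ lies in a finitely generated additive subgroup $\Gamma\subset\C$, then
$\rho(\Z[\cL])$ is a finitely generated abelian group.
\end{lemma}

\begin{proof}
The algebra $B=\rho(\C[\cL])$ is a product of matrix algebras. The trace on $B$ is a sum of
their matrix traces with positive integer multiplicities. So the form
$(b,b')\mapsto\tr(bb')$ on $B$ is non-degenerate, which gives a).

For b), choose $y_1,\dots,y_N\in\cL$ whose images form a basis of $B$. The map
$b\mapsto\big(\tr(b\rho(y_k))\big)_{k}$ is injective on $B$, and it sends $\rho(\Z[\cL])$
into $\Gamma^N$.
\end{proof}

\section{Open books and surgery}\label{books}

Fix a modular category $\cC$.

\subsection{Surgery in a 3-manifold}

\begin{lemma}\label{surgery}
Let $N_C$ be obtained from a 3-manifold $N$ by surgery along a link $C$. There is an integer
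$c$ such that, for all colored links $y\subset N\setminus C$,
$$\tau(N_C,y)=\kappa^c\,\tau\big(N,\,C(\omega)\sqcup y\big).$$
\end{lemma}

\begin{proof}
Present $N$ by surgery along $L\subset S^3$, with the surgery tori disjoint from $C$. Any
$y$ can be moved off these tori by an isotopy in $N\setminus C$. The link $L\sqcup C$ presents
$N_C$, so the claim follows from \eqref{tau} with $c=\sigma(L)-\sigma(L\sqcup C)$.
\end{proof}

\subsection{Twists}
Let $\Sigma$ be as in Section \ref{tqft}. We view an oriented simple closed curve $\gamma$ in
the interior of $\Sigma$ as a knot in a level of $\Sigma\times(0,1)$, with the surface
framing. Let $\gamma^\pm$ be this knot with the framing changed by $\pm1$. A \emph{twist} is
an element of the form
$$t=\gamma^\pm(\omega)\in\C[\cL].$$
We recall two classical facts.

\begin{enumerate}
\item[(T1)] Surgery along $\gamma^\pm$ has the same effect as cutting $\Sigma\times[0,1]$
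along the level of $\gamma$ and regluing by a Dehn twist about $\gamma$, right- or
left-handed according to the sign \cite{Li}. The identification is the identity outside a
neighborhood of $\gamma$. Every diffeomorphism of $\Sigma$ fixing $\partial\Sigma$ pointwise
is isotopic, relative to $\partial\Sigma$, to a product of Dehn twists
\cite{Li}, \cite[Chapter 4]{FM}.
\item[(T2)] Every 3-manifold has an open book decomposition with connected binding
\cite{My}. That is, for some $\Sigma$ and some diffeomorphism $f$ of $\Sigma$ fixing
$\partial\Sigma$ pointwise, it is the union of the mapping torus of $f$ and a solid torus
whose meridians are the circles $\{z\}\times S^1$, $z\in\partial\Sigma$.
\end{enumerate}

\subsection{The invariant of an open book}

\begin{prop}\label{book}
For every 3-manifold $M$ with a colored link $L'$ there are a surface $\Sigma$, a link
$x\in\cL$, twists $t_1,\dots,t_p$ and an integer $c$ such that
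\begin{equation}\label{ob}
\tau(M,L')=\kappa^c\sum_{i\in I}d_i\,\tr\rho_i(x\,t_1\cdots t_p).
\end{equation}
\end{prop}

\begin{proof}
Choose $(\Sigma,f)$ as in (T2). By (T1), the mapping torus of $f$ is obtained from
$\Sigma\times S^1$ by surgery along knots $\gamma_1^{\pm},\dots,\gamma_p^{\pm}$, with suitable
signs, lying at successively lower levels of $\Sigma\times(0,\frac12)$. Attaching the solid
torus of (T2) amounts to surgery along $K\subset\hS\times S^1$ with its product framing. So
$M$ is obtained from $\hS\times S^1$ by surgery along
$K\sqcup\gamma_1^\pm\sqcup\dots\sqcup\gamma_p^\pm$.

The complement in $M$ of the thickened page $\Sigma\times(\frac12,1)$ is a regular
neighborhood of another page, and hence of a graph. By general position, $L'$ can be moved
off this graph, and then isotoped to a link $x\subset\Sigma\times(\frac12,1)$. Put
$t_j=\gamma_j^\pm(\omega)$. Lemma \ref{surgery} gives
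\begin{align*}
\tau(M,L')&=\kappa^c\,\tau\big(\hS\times S^1,\;x\,t_1\cdots t_p\sqcup K(\omega)\big)\\
&=\kappa^c\sum_i d_i\,\cD^{-1}\,\tau\big(\hS\times S^1,\;x\,t_1\cdots t_p\sqcup K(V_i)\big).
\end{align*}
By \eqref{tr} and linearity, this is \eqref{ob}.
\end{proof}

\begin{rmk}
The factor $\cD^{-1}$ in the label $\omega$ of $K$ is exactly the one required by
\eqref{tr}. A binding with $b$ components would leave a factor $\cD^{1-b}$ in front of the
sum. This is why we take it connected.
\end{rmk}

\section{Proof of the integrality for modular categories}\label{modular}

In this section $\cC$ and $\cO$ are as in Theorem \ref{main3}. Note that $d_i\in\cO$, since
$d_i$ is the invariant of an unknot.

\begin{prop}\label{traces}
For every $i\in I$, every $x\in\cL$ and all twists $t_1,\dots,t_p$, the number
$\tr\rho_i(x\,t_1\cdots t_p)$ is an algebraic integer.
\end{prop}

\begin{proof}
Let $\rho$ be the direct sum of the composition factors of $\rho_i$. It is semisimple, and
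its character $\chi$ is still given by \eqref{tr}. Put $A=\rho(\Z[\cL])$. Then
$\rho(x)\in A$ and $\rho(t_j)\in\C A$. By Proposition \ref{key}, it suffices to prove the
following three statements, in which $t=\gamma^\pm(\omega)$ is an arbitrary twist.
\vskip2mm

\noindent
(1) \emph{$A$ is a finitely generated abelian group.}
Fix an $m$-component surgery presentation $L$ of $\hS\times S^1$. Expanding the labels
$\omega$ in \eqref{tau}, we see from the hypothesis on $\cC$ that
$$\chi(y)\in\kappa^{-\sigma(L)}\,\cD^{-m-1}\,\cO\qquad\text{for all }y\in\cL.$$
The group on the right is finitely generated and does not depend on $y$. So Lemma
\ref{form} b) applies.
\vskip2mm

\noindent
(2) \emph{$\rho(t)A\subset A\rho(t)$.}
Let $z\in\cL$, placed below $\gamma$. By (T1), surgery along $\gamma^\pm$ turns
$\Sigma\times[0,1]$ into another product of $\Sigma$ with an interval. In this product we can
push $z$ upward, to a colored link $z'\in\cL$ lying above $\gamma$.

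Now let $y\in\cL$, placed below everything else, and take $N=\hS\times S^1$ and
$C=\gamma^\pm$. The links $z\sqcup y\sqcup K(V_i)$ and $z'\sqcup y\sqcup K(V_i)$ are isotopic
in $N_C$. By Lemma \ref{surgery} and \eqref{tr},
$$\chi(t\,z\,y)=\chi(z'\,t\,y).$$
Since $y$ is arbitrary, Lemma \ref{form} a) gives $\rho(t)\rho(z)=\rho(z')\rho(t)$. The
operators $\rho(z)$ generate $A$ additively, and the claim follows.
\vskip2mm

\noindent
(3) \emph{$\rho(t)$ has finite order.}
By (M1) and \eqref{tr}, for all $a,b\in R$ and $y\in\cL$ we have
$$\chi\big(\gamma(a)\gamma(b)y\big)=\chi\big(\gamma(ab)y\big),\qquad
\chi\big(\gamma(1)y\big)=\chi(y),\qquad
\chi(ty)=\chi\big(\gamma(\omega_\pm)y\big).$$
By Lemma \ref{form} a), the map $a\mapsto\rho(\gamma(a))$ is a unital algebra homomorphism on
$R$ which sends $\omega_\pm$ to $\rho(t)$. By (M2), $\omega_\pm$ has finite order.
\end{proof}

\subsection*{Proof of Theorem \ref{main3}}
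In \eqref{ob}, $\kappa$ is a root of unity, the $d_i$ lie in $\cO$, and the traces are
algebraic integers by Proposition \ref{traces}.\qed

\begin{rmk}\label{higher}
For every simple Lie algebra $\mathfrak g$, the quantum invariants of colored links in $S^3$
are Laurent polynomials over $\Z$ in a fixed root of $q$ \cite{Le1}. So Theorem \ref{main3}
applies whenever the fusion category of $U_q(\mathfrak g)$ at a root of unity is modular, and
likewise to its modular subcategories.
\end{rmk}

\section{Proof of the integrality in the $SO(3)$ case}\label{so3}

It remains to match the invariants of Section \ref{wrt} with those of modular categories. By
(J2), we may assume from now on that all colors of $L'$ lie in $\{1,\dots,r-1\}$.

\begin{prop}\label{standard}
Suppose that $\zeta$ has order $4r$ and that all colors of $L'$ belong to $I^G$. Then
$\tau^G_{M,L'}(\xi)$ is an algebraic integer, both for $G=SU(2)$ and for $G=SO(3)$.
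\end{prop}

\begin{proof}
Any two roots of unity of order $4r$ are exchanged by an automorphism of $\overline{\Q}$.
By (J1), it carries the sums \eqref{F} at one root to those at the other. It does the same
to $\cD^G$ up to sign, because $(\cD^G)^2=F^G_+F^G_-$. So we may assume
$\zeta=\exp(\pi\sqrt{-1}/2r)$.

At this root the quantum $sl_2$-modules $V_1,\dots,V_{r-1}$ are the simple objects of a
modular category, with link invariant $J_L(\bn)$ and $S_{jk}=[jk]$; see \cite{RT} and
\cite[Section 3.3]{BK}. Its invariant \eqref{tau}, with $\cD=\cD^{SU(2)}$, is
$\tau^{SU(2)}$.

For odd $r$, the objects $V_n$ with $n$ odd span a fusion subcategory, which is also modular.
Indeed, it is trivial for $r=3$. For $r\geq5$ the numbers $\phi_k(V_3)=\xi^k+1+\xi^{-k}$,
$k\in I^{SO(3)}$, are distinct. So these $\phi_k$ restrict to distinct, hence linearly
independent, characters of the fusion algebra of the subcategory, and its $S$-matrix is
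invertible. Its invariant \eqref{tau}, with $\cD=\cD^{SO(3)}$, is $\tau^{SO(3)}$.

By (J1), Theorem \ref{main3} applies to both categories with $\cO=\Z[\zeta]$.
\end{proof}

\subsection*{Proof of Theorem \ref{main2}}
Let $r$ be odd, and let $\zeta$ be any fourth root of $\xi$. If a component of $L'$ has an
even color $s$, replace it by the odd color $r-s$. By (J3), each term of
$F^{SO(3)}_{L\sqcup L'}$ is multiplied by $-\zeta^{re}$. The colors of $L$ are odd, so they
contribute multiples of $4$ to $e$. As $\zeta^{4r}=1$, the factor is the same root of unity
for all terms. Hence we may assume that all colors of $L'$ belong to $I^{SO(3)}$.

By (J1), the number \eqref{tauG} then depends only on $\xi$, and not on $\zeta$. We may
choose $\zeta$ of order $4r$ and apply Proposition \ref{standard}.\qed

\section{Proof of the integrality in the $SU(2)$ case}\label{su2}

\subsection*{Proof of Theorem \ref{main1}}
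If $\zeta$ has order $4r$, which is always so for even $r$, the theorem is Proposition
\ref{standard}.

In the only remaining case, $r$ is odd and $\zeta^r=1$. By (J3), the substitution
$n_i\mapsto r-n_i$ changes the signs of both $J_{L\sqcup L'}(\bn,\bs)$ and $[n_i]$. So it
preserves the terms of \eqref{F}, while it exchanges the odd and even values of $n_i$.
Therefore
$$F^{SU(2)}_{L\sqcup L'}=2^m\,F^{SO(3)}_{L\sqcup L'},\qquad
F^{SU(2)}_\pm=2F^{SO(3)}_\pm,\qquad \cD^{SU(2)}=2\,\cD^{SO(3)}.$$
Since $m=\beta_++\beta_-+\beta$, the powers of $2$ cancel in \eqref{tauG}. Thus
$\tau^{SU(2)}_{M,L'}(\xi)=\tau^{SO(3)}_{M,L'}(\xi)$, which is an algebraic integer by
Theorem \ref{main2}.\qed

\begin{thebibliography}{BHMV}

\bibitem[BK]{BK} B. Bakalov, A. Kirillov, Jr., \emph{Lectures on tensor categories and
modular functors}, University Lecture Series 21, Amer. Math. Soc., 2001.

\bibitem[Ba]{Ba} H. Bass, \emph{Groups of integral representation type}, Pacific J. Math.
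\textbf{86} (1980), 15--51.

\bibitem[BCL]{BCL} A. Beliakova, Q. Chen, T. Le, \emph{On the integrality of the
Witten--Reshetikhin--Turaev 3-manifold invariants}, Quantum Topol. \textbf{5} (2014),
99--141; arXiv:1010.4750.

\bibitem[BL]{BL} A. Beliakova, T. Le, \emph{Integrality of quantum 3-manifold invariants and
a rational surgery formula}, Compos. Math. \textbf{143} (2007), 1593--1612.

\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, \emph{Topological
quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995),
883--927.

\bibitem[FM]{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton
University Press, 2012.

\bibitem[Gi]{Gi} P. Gilmer, \emph{Integrality for TQFTs}, Duke Math. J. \textbf{125} (2004),
389--413.

\bibitem[Ha]{Ha} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for
integral homology spheres}, Invent. Math. \textbf{171} (2008), 1--81.

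\bibitem[HL]{HL} K. Habiro, T. Le, \emph{Unified quantum invariants for integral homology
spheres associated with simple Lie algebras}, Geom. Topol. \textbf{20} (2016), 2687--2835.

\bibitem[KM]{KM} R. Kirby, P. Melvin, \emph{The 3-manifold invariants of Witten and
Reshetikhin--Turaev for $sl(2,\C)$}, Invent. Math. \textbf{105} (1991), 473--545.

\bibitem[Le1]{Le1} T. Le, \emph{Integrality and symmetry of quantum link invariants}, Duke
Math. J. \textbf{102} (2000), 273--306.

\bibitem[Le2]{Le2} T. Le, \emph{Quantum invariants of 3-manifolds: integrality, splitting,
and perturbative expansion}, Topology Appl. \textbf{127} (2003), 125--152.

\bibitem[Le3]{Le3} T. Le, \emph{Strong integrality of quantum invariants of 3-manifolds},
Trans. Amer. Math. Soc. \textbf{360} (2008), 2941--2963.

\bibitem[Li]{Li} W. B. R. Lickorish, \emph{A representation of orientable combinatorial
3-manifolds}, Ann. of Math. \textbf{76} (1962), 531--540.

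\bibitem[MR]{MR} G. Masbaum, J. Roberts, \emph{A simple proof of integrality of quantum
invariants at prime roots of unity}, Math. Proc. Cambridge Philos. Soc. \textbf{121} (1997),
443--454.

\bibitem[MW]{MW} G. Masbaum, H. Wenzl, \emph{Integral modular categories and integrality of
quantum invariants at roots of unity of prime order}, J. Reine Angew. Math. \textbf{505}
(1998), 209--235.

\bibitem[Mu]{Mu} H. Murakami, \emph{Quantum $SO(3)$-invariants dominate the
$SU(2)$-invariant of Casson and Walker}, Math. Proc. Cambridge Philos. Soc. \textbf{117}
(1995), 237--249.

\bibitem[My]{My} R. Myers, \emph{Open book decompositions of 3-manifolds}, Proc. Amer. Math.
Soc. \textbf{72} (1978), 397--402.

\bibitem[RT]{RT} N. Reshetikhin, V. Turaev, \emph{Invariants of 3-manifolds via link
polynomials and quantum groups}, Invent. Math. \textbf{103} (1991), 547--597.

\bibitem[Ro]{Ro} J. Roberts, \emph{Skeins and mapping class groups}, Math. Proc. Cambridge
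Philos. Soc. \textbf{115} (1994), 53--77.

\bibitem[TY]{TY} T. Takata, Y. Yokota, \emph{The $PSU(N)$ invariants of 3-manifolds are
algebraic integers}, J. Knot Theory Ramifications \textbf{8} (1999), 521--532.

\bibitem[Tu]{Tu} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter
Studies in Mathematics 18, de Gruyter, 1994.

\bibitem[Wi]{Wi} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math.
Phys. \textbf{121} (1989), 351--399.

\end{thebibliography}

\end{document}
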